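\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcounter{pp}[subsection]
\renewcommand{\thepp}{\thesubsection.\alph{pp}}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{pp}\textbf{(\thepp) #1.}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sU}{\mathcal{U}}

\begin{document}

\title[Potential density in a complete family]{Calabi-Yau threefolds from binary forms and potential density in a complete family of Picard number one}
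\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational points on Calabi-Yau double covers of the quintic del Pezzo threefold. These threefolds are smooth and simply connected, have Picard number one, and form a complete family with 101 moduli. We prove that the members which have a Zariski dense set of points over some number field are dense in the moduli space, even for the Euclidean topology. The proof reduces the problem to an elliptic surface lying over the boundary of an $SL_2$-orbit, whose Noether-Lefschetz loci are dense. For double covers of the Mukai-Umemura threefold the same reduction leads to a rational surface, and potential density holds under an explicit Zariski open condition.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{\textbf{\textup{Introduction}}}

Let $F(t)$ be a quartic polynomial over $\Q$ whose constant term is a nonzero square. The curve $w^2=F(t)$ has two rational points above $t=0$, and a procedure going back to Fermat produces new points from them. The procedure gives infinitely many points when the difference of the two initial points is not torsion. Applied in families, it is one of the few known ways to find many rational points on a variety with trivial canonical bundle.

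A variety $Y$ over a number field $k$ satisfies \textit{potential density} if $Y(k')$ is Zariski dense for some finite extension $k'/k$. This is conjectured for all smooth projective varieties with trivial canonical bundle \cite{HarT,Ca}. Bogomolov and Tschinkel \cite{BT2} proved it for elliptic K3 surfaces. Since these are dense in the moduli spaces of polarized K3 surfaces, the conjecture holds on a dense subset of each such moduli space. Amerik and Voisin \cite{AV} proved it for many members of the complete family of varieties of lines on cubic fourfolds, including members of Picard number one, by means of a rational self-map. See \cite{Go} for recent work on hyperk\"ahler varieties, and \cite{HasT} for results over function fields.

For Calabi-Yau threefolds, the problem of finding examples was raised by Tschinkel \cite[after Problem 3.5]{Ts}. Examples were found by Bogomolov, Halle, Pazuki and Tanimoto \cite{BHPT} and by Suzuki \cite{Su}. They use abelian or elliptic fibrations, and so have Picard number at least two. A Calabi-Yau threefold of Picard number one has no fibration and has only finitely many birational automorphisms. Moreover, since $h^{2,0}=0$, its Picard number never jumps under deformation. Thus nothing in its moduli space corresponds in an obvious way to the dense set of elliptic K3 surfaces. It is then natural to ask whether there is a complete family of simply connected Calabi-Yau threefolds of Picard number one in which potential density holds on a dense set of members.

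In this paper, we will answer this question affirmatively. Our family consists of the double covers $Y_q$ of the quintic del Pezzo threefold $V_5$ branched along smooth quartic sections $\{q=0\}$. It is complete and has 101 moduli. We will show that the algebraic $q$ for which $Y_q$ satisfies potential density are dense, for the Euclidean topology, in the space of all $q$ (\textbf{Theorem \ref{thm:main}}). To show this, we describe $V_5$ as the closure of an $SL_2$-orbit of binary forms. The boundary of the orbit gives a surface $S_q$, and we prove that potential density for $S_q$ implies potential density for $Y_q$ (\textbf{Proposition \ref{prop:reduction}}). The surface $S_q$ has a genus one fibration and $h^{2,0}=9$, so that its Picard number does jump. Its Noether-Lefschetz loci take the place of those which are missing for $Y_q$.

The same reduction applies to double covers of the Mukai-Umemura threefold $V_{22}$. Here $S_q$ turns out to be rational, and we obtain potential density for every smooth branch divisor which does not contain the closed orbit (\textbf{Theorem \ref{thm:MU}}). These double covers have codimension six in their moduli space. We do not prove potential density for all members of either deformation family; see Remark \ref{rem:limits}.

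Two of our tools are well known. The method of spreading rational points along genus one curves from a ramified multisection is due to Harris and Tschinkel \cite{HarT} and Bogomolov and Tschinkel \cite{BT1}. The infinitesimal criterion for the density of Noether-Lefschetz loci is due to Green \cite[Sect.5]{CHM}, \cite[Sect.5.3.4]{Vo}; for elliptic surfaces with a section these loci were studied by Cox \cite{Cox}. The lines and conics which we use are classical \cite{MU,FN,KPS}.

\vskip0.2cm

The paper is organized as follows. In Section 2, we introduce the two Fano threefolds and their double covers, and count moduli. In Section 3, we pass from the surface $S_q$ to the threefold $Y_q$. In Sections 4 and 5, we study $S_q$ for $V_{22}$ and $V_5$, respectively. In Section 6, we prove that $S_q$ has a section for a dense set of $q$. In Section 7, we put these results together to obtain the main theorems. A lemma on the polynomial Pell equation is proved in Appendix A. Throughout, number fields are subfields of $\Qb\subset\C$.

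\section{\textbf{\textup{Double coverings of $V_5$ and $V_{22}$}}}

\subsection{Fano threefolds from binary forms}

Let $R_n$ be the space of binary forms of degree $n$ in $x,y$. For linear forms $u=u_0x+u_1y$ and $v=v_0x+v_1y$, we set $[u,v]:=u_0v_1-u_1v_0$. We write $\PP^1=\PP(R_1)$.

\para{Orbit closures} Using the octahedral and the icosahedral forms, we define
\[
\begin{aligned}
V_5&:=\overline{SL_2\cdot[\,xy(x^4-y^4)\,]}\subset\PP(R_6),\\
V_{22}&:=\overline{SL_2\cdot[\,xy(x^{10}+11x^5y^5-y^{10}):1\,]}\subset\PP(R_{12}\oplus R_0).
\end{aligned}
\]
Both are defined over $\Q$. We denote either of them by $W$, its hyperplane class by $H$, and the coordinate on $R_0$ by $z$. The following facts are due to Mukai and Umemura \cite{MU}; see also \cite{IP,KPS}.

\begin{prop}\label{prop:MU}
The variety $W$ is a smooth, projectively normal Fano threefold with $\mathrm{Pic}\,W=\Z H$, $b_3(W)=0$ and $\mathrm{Aut}\,W=PGL_2$. We have $-K_W=2H$, $H^3=5$ for $V_5$, and $-K_W=H$, $H^3=22$ for $V_{22}$.
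\end{prop}

\para{Torus orbits} For $u,v\in R_1$ and a parameter $t$, we set
\begin{equation}\label{eq:gamma}
\gamma(u,v,t):=\begin{cases}
u^5v-t\,uv^5 & (W=V_5),\\[2pt]
\big(u^{11}v+11t\,u^6v^6-t^2uv^{11},\ t\,[u,v]^6\big) & (W=V_{22}).
\end{cases}
\end{equation}
With $(n,e)=(6,4)$ for $V_5$ and $(n,e)=(12,5)$ for $V_{22}$, we have
\begin{equation}\label{eq:homog}
\gamma(\alpha u,\beta v,t)=\alpha^{n-1}\beta\;\gamma\big(u,v,(\beta/\alpha)^e\,t\big).
\end{equation}

\begin{lem}\label{lem:gamma}
The vector $\gamma(u,v,t)$ lies in the affine cone over $W$. If $(u,v)$ runs over any standard affine chart $\mathbb{A}^2\subset\PP^1\times\PP^1$, then $\gamma$ defines a dominant rational map $\mathbb{A}^2\times\mathbb{A}^1\dashrightarrow W$.
\end{lem}

\begin{proof}
Let $GL_2$ act on $R_0$ by $\det^6$. Then scalars act trivially on both projective spaces, so that the open orbit is also a $GL_2$-orbit. For $[u,v]\neq0$ and $\beta\ne0$, the substitution $(x,y)\mapsto(u,\beta v)$ sends the vector defining $W$ to $\beta\,\gamma(u,v,\beta^e)$. As $(u,v)$ runs over a chart, these substitutions fill a dense subset of $PGL_2$. Both claims follow.
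\end{proof}

For $[u,v]\ne 0$, the curve $t\mapsto\gamma(u,v,t)$ is the closure of an orbit of the torus fixing $[u]$ and $[v]$. It is a line on $V_5$ and a conic on $V_{22}$. In both cases its anticanonical degree is two.

\para{The boundary} Setting $t=0$, we obtain a morphism
\[
\nu:\PP^1\times\PP^1\to W,\qquad (u,v)\mapsto[u^{n-1}v],
\]
with $\nu^*H=\sO(n-1,1)$. It maps the diagonal onto the closed orbit $\Gamma:=\{[u^n]\}$. The map $\nu$ is injective by unique factorization. It is an immersion away from the diagonal: by equivariance it suffices to look at $(u,v)=(x,y)$, where the two partial derivatives $(n-1)x^{n-2}y^2$ and $x^n$ are independent modulo $x^{n-1}y$.

\subsection{Calabi-Yau threefolds $Y_q$}

Let $q\in H^0(W,-2K_W)$. By projective normality, $q$ is represented by a quartic form for $V_5$ and by a quadratic form for $V_{22}$. When $Q:=\{q=0\}\subset W$ is smooth, we have the smooth double cover
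\[
\pi:Y_q=\{w^2=q\}\to W
\]
in the total space of $-K_W$. The next two propositions are standard (cf.\ \cite{Cy,CvS}), and we include the short proofs.

\begin{prop}\label{prop:CY}
The threefold $Y_q$ is simply connected and has trivial canonical bundle. Its geometric Picard group is $\Z\,\pi^*H$, with $(\pi^*H)^3=10$ for $V_5$ and $(\pi^*H)^3=44$ for $V_{22}$.
\end{prop}

\begin{proof}
The canonical bundle is trivial by the Hurwitz formula. The ramification divisor is ample in $Y_q$ and is isomorphic to $Q$. Hence $\pi_1(Y_q)\simeq\pi_1(Q)\simeq\pi_1(W)=1$ by the Lefschetz theorem. The anti-invariant part of $H^2(Y_q,\C)$ is $H^2_c(W\setminus Q,\mathbb{L})$ for a local system $\mathbb{L}$ of rank one. It vanishes since $W\setminus Q$ is smooth and affine of dimension three. Therefore $b_2(Y_q)=1$ and $\mathrm{Pic}\,Y_q\simeq H^2(Y_q,\Z)\simeq\Z$. The class $\pi^*H$ is a generator because $10$ and $44$ are cube-free.
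\end{proof}

\begin{prop}\label{prop:moduli}
(1) For $W=V_5$, we have $h^1(T_{Y_q})=101$. The family $\{Y_q\}$ is complete, i.e., its Kodaira-Spencer map is surjective at every smooth member.

(2) For $W=V_{22}$, we have $h^1(T_{Y_q})=65$, and the Kodaira-Spencer map has rank $56$.
\end{prop}

\begin{proof}
We have $\pi_*T_{Y_q}=T_W(-\log Q)\oplus(T_W\otimes K_W)$. The second summand is $\Omega^2_W$, which has no $H^1$ since $b_3(W)=0$. Also $H^0(T_{Y_q})\simeq H^0(\Omega_{Y_q}^2)=0$, and $H^1(\sO_Q(Q))=0$ by Kodaira vanishing. Hence the sequence $0\to T_W(-\log Q)\to T_W\to\sO_Q(Q)\to0$ gives
\[
0\to H^0(T_W)\to H^0(\sO_Q(Q))\to H^1(T_{Y_q})\to H^1(T_W)\to0,
\]
where the middle arrow is induced by the Kodaira-Spencer map. By Riemann-Roch, $(h^0(-2K_W),\chi(T_W))$ equals $(105,3)$ for $V_5$ and $(60,-6)$ for $V_{22}$. We have $h^0(T_W)=3$, and $H^i(T_W)=0$ for $i\geq2$ by Nakano vanishing. Thus $h^1(T_W)=0$ and $9$, respectively, and the middle arrow has rank $104-3$ and $59-3$, respectively.
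\end{proof}

\section{\textbf{\textup{Rational points from the boundary}}}

\subsection{Families of quartics with square constant term}

The following proposition is a variant of \cite[Prop.2.2]{BT1}. The only difference is that the fiber over the ramification point $b_0$ is allowed to be singular.

\begin{prop}\label{prop:step}
Let $B$ be a smooth, geometrically integral variety over a number field $k$, such that $B(k)$ is Zariski dense. Let $F=F_0+F_1t+\cdots+F_4t^4$ with $F_i\in\sO(B)$. Assume that
\begin{enumerate}
\item $F_0=r^2$ for a nonzero $r\in\sO(B)$, and
\item $r(b_0)=0$ and $F_1(b_0)\neq0$ at some point $b_0\in B(\Qb)$.
\end{enumerate}
Then $Z:=\{w^2=F\}\subset B\times\mathbb{A}^2$ is geometrically integral, and $Z(k)$ is Zariski dense.
\end{prop}

\begin{proof}
The order of vanishing at $b_0$ is a discrete valuation on $\Qb(B)$ with residue characteristic zero. The reduction of $F$ is $F(b_0,t)$, which has a simple zero at $t=0$. By Gauss's lemma, $F$ is not a square in $\Qb(B)[t]$. Hence $Z$ is geometrically integral.

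Put $K=k(B)$ and write $F=G^2\widetilde F$ with $G,\widetilde F\in K[t]$ and $\widetilde F$ squarefree. Then $\widetilde F(0)=(r/G(0))^2$, so that $\widetilde F$ is not constant. If $\deg\widetilde F\leq2$, the curve $w^2=\widetilde F(t)$ is a smooth conic with a $K$-point. Then $Z$ is birational to $B\times\PP^1$ over $k$, and the claim follows.

Otherwise $F$ is squarefree of degree three or four. The smooth projective model $E/K$ of $w^2=F(t)$ has genus one, and has the two points $P_\pm=(0,\pm r)$. With $s=1/t$, the curve $E\setminus\{P_+,P_-\}$ has coordinate ring $K[s,\sqrt D]$, where
\[
D(s)=r^2s^4+F_1s^3+F_2s^2+F_3s+F_4.
\]
Suppose that $P_+-P_-$ is torsion. Then $K[s,\sqrt D]$ has a nonconstant unit $\varepsilon$, whose norm is a constant $c\in K^*$. The unit $\varepsilon^2/c=M+N\sqrt D$ satisfies $M^2-DN^2=1$ with $N\neq0$. But $D$ has degree four, and its reduction has degree three by (2). This contradicts Lemma \ref{lem:Pell}.

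Hence, over a dense open subset of $B$, we have an elliptic scheme with origin $P_-$ and a section $P_+$ of infinite order. By Merel's theorem \cite{Me}, there is an integer $m>0$ which kills the torsion points of all elliptic curves over $k$. The locus where $mP_+=0$ is a proper closed subset. For $b\in B(k)$ outside it, the fiber over $b$ has infinitely many $k$-points. Therefore $Z(k)$ is Zariski dense.
\end{proof}

\subsection{The surface $S_q$}

Let us restrict $q$ to the torus orbits (\ref{eq:gamma}), and write
\begin{equation}\label{eq:expansion}
q\big(\gamma(u,v,t)\big)=f_q(u,v)+g_q(u,v)\,t+\cdots.
\end{equation}
This is a polynomial of degree at most four in $t$, and $f_q=\nu^*q$. By (\ref{eq:homog}), the coefficients are bihomogeneous in $(u,v)$. Their bidegrees, and the value of $g_q$ on the diagonal, are as follows:
\begin{equation}\label{eq:table}
\begin{array}{c|ccc}
W & f_q & g_q & g_q(u,u)\\ \hline
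V_5 & (20,4) & (16,8) & -4\,q(u^6)\\
V_{22} & (22,2) & (17,7) & 22\,q(u^{12})
\end{array}
\end{equation}
The last column follows from $\gamma(u,u,t)=(1-t)u^6$ and $\gamma(u,u,t)=(1+11t-t^2)u^{12}$, respectively.

\begin{defn}
We denote by $S_q$ the double cover $\{r^2=f_q(u,v)\}$ of $\PP^1\times\PP^1$, and by $p:S_q\to\PP^1$ its projection to the $u$-line.
\end{defn}

\begin{prop}\label{prop:reduction}
Let $q$ be defined over a number field $k$. Assume that $Q$ is smooth, $\Gamma\not\subset Q$, and $f_q$ is squarefree. If $S_q(k)$ is Zariski dense in $S_q$, then $Y_q(k)$ is Zariski dense in $Y_q$.
\end{prop}

\begin{proof}
Since $\Gamma\not\subset Q$, we have $g_q\neq0$ by (\ref{eq:table}). The degree of $g_q$ in $u$ is smaller than that of $f_q$, so $f_q$ does not divide $g_q$. As $f_q$ is squarefree, the curve $\{f_q=0\}$ has a smooth $\Qb$-point at which $g_q\neq0$. The point $b_0\in S_q$ above it is a smooth point of $S_q$.

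Take a standard affine chart of $\PP^1\times\PP^1$ containing the image of $b_0$, and let $B$ be the smooth locus of its preimage in $S_q$. This is geometrically integral since $f_q$ is squarefree. We apply Proposition \ref{prop:step} to $B$ and the polynomial (\ref{eq:expansion}). We obtain a threefold $Z$ with dense $k$-points, together with the rational map
\[
Z\dashrightarrow Y_q,\qquad (u,v,r;t,w)\mapsto\big(\gamma(u,v,t),w\big).
\]
Its composite with $\pi$ is dominant by Lemma \ref{lem:gamma}. Since $Y_q$ is irreducible of dimension three, the map itself is dominant.
\end{proof}

\section{\textbf{\textup{The surface $S_q$ for $V_{22}$}}}

In this section $W=V_{22}$. Here the smoothness of $Q$ already controls the curve $\{f_q=0\}$.

\begin{lem}\label{lem:reduced}
If $Q$ is smooth and $\Gamma\not\subset Q$, then $f_q$ is squarefree.
\end{lem}

\begin{proof}
The form $f_q$ does not vanish identically on the diagonal. Suppose that it vanishes to order at least two along an irreducible curve $C$. Then $C$ is not the diagonal. Let $\varphi:\widetilde C\to W$ be the map from the normalization induced by $\nu$. Both $q$ and $z$ vanish on the image of $\varphi$, so their differentials define maps
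\[
dq:\varphi^*\sO(-2)\to\varphi^*\Omega^1_W,\qquad dz:\varphi^*\sO(-1)\to\varphi^*\Omega^1_W.
\]
The first is the inclusion of a subbundle, since $Q$ is smooth. The second is nonzero, since $z(\gamma(u,v,t))=t[u,v]^6$ has a simple zero at $t=0$ when $[u,v]\neq0$.

At a general point of $C$, the image of $d\nu$ is a plane in the three dimensional tangent space of $W$. Both $dq$ and $dz$ annihilate this plane, so they are proportional. Hence $dz$ factors through the subbundle $\varphi^*\sO(-2)$. This gives a nonzero section of $\varphi^*\sO(-1)$, which is impossible because this line bundle has negative degree.
\end{proof}

\begin{prop}\label{prop:rational}
If $Q$ is smooth and $\Gamma\not\subset Q$, then $S_q$ is geometrically rational.
\end{prop}

\begin{proof}
By Lemma \ref{lem:reduced} and (\ref{eq:table}), $f_q$ is a squarefree binary quadratic form in $v$ over the function field of the $u$-line. Hence the generic fiber of $p$ is a smooth conic. Over an algebraically closed ground field, it has a rational point by Tsen's theorem.
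\end{proof}

\section{\textbf{\textup{The surface $S_q$ for $V_5$}}}

In this section and the next, $W=V_5$. We set $\mathbb{V}:=H^0(V_5,\sO(4))\simeq\C^{105}$, and define the Zariski open subset
\[
\sU:=\big\{q\in\mathbb{V}\ \big|\ Q\text{ and }\{f_q=0\}\text{ are smooth, and }\Gamma\not\subset Q\big\}.
\]
We will see in Lemma \ref{lem:special} that $\sU$ is not empty. For $q\in\sU$, the branch curve $\{f_q=0\}$ is smooth and ample, hence irreducible. The surface $S_q$ is smooth, and $p$ is a genus one fibration with $K_{S_q}=p^*\sO(8)$. We denote the class of a fiber by $\Phi$.

\subsection{Rational points from a section}

A section of $p$ over a field $k$ is the same as an identity
\begin{equation}\label{eq:section}
f_q\big(u,v(u)\big)=h(u)^2,
\end{equation}
where the two coefficients of $v(u)\in R_1$ are coprime forms in $u$ of some degree $d\geq0$, $h$ is a form of degree $10+2d$, and all of them are defined over $k$. It turns out that no further condition on the section is needed.

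\begin{prop}\label{prop:section}
Let $k$ be a number field and $q\in\sU(k)$. If $p$ has a section over $k$, then $S_q(k)$ and $Y_q(k)$ are Zariski dense.
\end{prop}

\begin{proof}
The branch curve is irreducible of degree four in $v$, so it does not contain the graph of $v(u)$. Hence $h\neq0$. Since $\deg h>0$, it has a zero $b_0\in\PP^1(\Qb)$. Choose $v'\in\{x,y\}$ which is not proportional to $v(b_0)$. In a standard chart of the $u$-line containing $b_0$, let $B$ be the open set $[v(u),v']\neq0$, and put
\[
F(t):=f_q\big(u,v(u)+tv'\big)=h(u)^2+F_1(u)\,t+\cdots+F_4(u)\,t^4.
\]
Then $(u,t)$ are coordinates on an open subset of $\PP^1\times\PP^1$, and $\{w^2=F\}$ is an open subset of $S_q$. At $(b_0,0)$, both $F$ and its derivative in $u$ vanish. The branch curve is smooth, so that $F_1(b_0)\neq0$. By Proposition \ref{prop:step}, $S_q(k)$ is Zariski dense. The claim for $Y_q$ follows from Proposition \ref{prop:reduction}.
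\end{proof}

\subsection{Sections of degree zero}

The curve $\Lambda:=\{[u^5y]\}\subset V_5$ is a rational normal quintic. Every form of degree $20$ in $u$ is a quartic polynomial in the coefficients of $u^5y$. Thus the restriction map
\begin{equation}\label{eq:restriction}
\mathbb{V}\to H^0(\PP^1,\sO(20)),\qquad q\mapsto f_q(u,y)
\end{equation}
is surjective. We fix a form $h(u)$ of degree $10$ over $\Q$ with distinct zeros $u^{(1)},\dots,u^{(10)}$, none of which is $[y]$. Then
\[
\mathcal{A}:=\{q\in\mathbb{V}\mid f_q(u,y)=h(u)^2\}
\]
is a nonempty affine space defined over $\Q$.

\begin{lem}\label{lem:special}
A general member of $\mathcal{A}$ belongs to $\sU$.
\end{lem}

\begin{proof}
For $q\in\mathcal{A}$ we have $q(y^6)=h(y)^2\neq0$, so that $\Gamma\not\subset Q$.

The space $\mathcal{A}$ is a translate of $H^0(V_5,\mathcal{I}_\Lambda(4))$. The sheaf $\mathcal{I}_\Lambda(4)$ is globally generated, since the ideal of a rational normal curve is generated in degrees at most two. Hence the linear system spanned by $\mathcal{A}$ has only the ten base points $\nu(u^{(i)},y)$. As $\nu$ is injective, its pullback to $\PP^1\times\PP^1$ has only the base points $(u^{(i)},y)$. By Bertini's theorem, $Q$ and $\{f_q=0\}$ are smooth away from these points for general $q\in\mathcal{A}$.

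By global generation again, the differential $dq$ at $\nu(u^{(i)},y)$ runs over the whole conormal space of $\Lambda$ as $q$ runs over $\mathcal{A}$. Since $\nu$ is an immersion at $(u^{(i)},y)$, the derivative of $\nu$ in the $v$-direction is not tangent to $\Lambda$. Therefore, for general $q\in\mathcal{A}$, the derivative of $f_q$ in the $v$-direction is nonzero at all ten points. Thus $Q$ and $\{f_q=0\}$ are smooth there as well.
\end{proof}

\section{\textbf{\textup{Noether-Lefschetz loci of $S_q$}}}

We now study the set
\[
\sN:=\{q\in\sU\mid p:S_q\to\PP^1\text{ has a section}\}.
\]
For large $d$, it seems difficult to solve the equation (\ref{eq:section}) directly. We use the Hodge structure of $S_q$ instead.

\begin{lem}\label{lem:odd}
If $S_q$ has an integral class $\lambda$ of type $(1,1)$ such that $\lambda\cdot\Phi$ is odd, then $q\in\sN$.
\end{lem}

\begin{proof}
By the Lefschetz theorem on $(1,1)$-classes, the generic fiber of $p$ has a divisor of odd degree. It also has a divisor of degree two, given by $v=y$. Hence it has a divisor of degree one. On a curve of genus one, such a divisor is linearly equivalent to a rational point.
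\end{proof}

\subsection{Infinitesimal variation of a section}

The surfaces $S_q$ form a smooth projective family over the connected base $\sU$. Let $\kappa_q:\mathbb{V}\to H^1(T_{S_q})$ be its Kodaira-Spencer map. For $\lambda\in H^1(\Omega^1_{S_q})$, we define
\[
\mu_{q,\lambda}:\mathbb{V}\to H^2(\sO_{S_q}),\qquad\xi\mapsto\kappa_q(\xi)\cup\lambda.
\]
Note that $\mathbb{V}$ moves the branch curve only through forms $\nu^*\xi$, and not through all forms of bidegree $(20,4)$. The next proposition shows that these directions are sufficient.

\begin{prop}\label{prop:surjective}
Let $q_0\in\mathcal{A}\cap\sU$, and let $C\subset S_{q_0}$ be the section given by $v=y$, $r=h(u)$. Then $\mu_{q_0,[C]}$ is surjective.
\end{prop}

\begin{proof}
We write $S=S_{q_0}$, and consider the maps
\[
\mathbb{V}\xrightarrow{\ \kappa\ }H^1(T_S)\xrightarrow{\ \rho\ }H^1(N_{C/S})\xrightarrow{\ \sigma\ }H^2(\sO_S).
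\]
Here $\rho$ is induced by $T_S\to N_{C/S}$, and $\sigma$ is the connecting map of the sequence $0\to\sO_S\to\sO_S(C)\to N_{C/S}\to0$, i.e., the semi-regularity map \cite{Bl}.

The composite $\sigma\rho$ is the cup product with $[C]$ up to a nonzero constant. Indeed, let $c_i$ be local equations of $C$ and let $\theta_{ij}$ be a cocycle of vector fields. Then $\rho(\theta)$ lifts to the cochain $\theta_{ij}(c_j)/c_j$ of $\sO_S(C)$, whose coboundary is $\theta_{ij}(\log(c_j/c_l))$. It therefore suffices to show that $\sigma$ and $\rho\kappa$ are surjective.

The class $\Phi$ is nef and $(K_S-C)\cdot\Phi=-1$. Hence $H^2(\sO_S(C))=H^0(K_S-C)^\vee=0$, and $\sigma$ is surjective.

Let $\mathbb{T}$ be the total space of $\sO(10,2)$ over $\PP^1\times\PP^1$. The surface $S$ is a divisor in $\mathbb{T}$, and $N_{S/\mathbb{T}}$ is the pullback of $\sO(20,4)$. Up to sign, $\kappa(\xi)$ is the image of $\nu^*\xi\in H^0(N_{S/\mathbb{T}})$ under the connecting map of the normal sequence of $S$. That sequence maps to
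\[
0\to N_{C/S}\to N_{C/\mathbb{T}}\to N_{S/\mathbb{T}}|_C\to0.
\]
Hence $\rho\kappa$ is, up to sign, the composite of the restriction $\mathbb{V}\to H^0(N_{S/\mathbb{T}}|_C)$ and the connecting map $H^0(N_{S/\mathbb{T}}|_C)\to H^1(N_{C/S})$. The restriction is the surjective map (\ref{eq:restriction}). The curve $C$ is a section of $\mathbb{T}$ over the ruling $\{v=y\}$, so that we have
\[
0\to\sO_{\PP^1}(10)\to N_{C/\mathbb{T}}\to\sO_{\PP^1}\to0.
\]
Thus $H^1(N_{C/\mathbb{T}})=0$, and the connecting map is also surjective.
\end{proof}

\subsection{Density of $\sN$}

We follow Green's argument \cite[Sect.5.3.4]{Vo}, keeping track of the parity of the fiber degree.

\begin{prop}\label{prop:NL}
The set $\sN$ is dense in $\mathbb{V}$ for the Euclidean topology.
\end{prop}

\begin{proof}
The spaces $H^1(\Omega^1_{S_q})$ form an algebraic vector bundle over $\sU$. The pairs $(q,\lambda)$ for which $\mu_{q,\lambda}$ is surjective form a Zariski open subset of its total space. This subset is not empty by Proposition \ref{prop:surjective}, so its image $\sU'\subset\sU$ is a dense open subset. It suffices to show that every ball $\Delta\subset\sU$ centered at a point $q_1\in\sU'$ meets $\sN$.

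The real classes are Zariski dense in $H^{1,1}(S_{q_1})$. Hence there is a real class $\lambda_1$ of type $(1,1)$ such that $\mu_{q_1,\lambda_1}$ is surjective. We identify $H^2(S_q,\R)$ for $q\in\Delta$ with $H_\R:=H^2(S_{q_1},\R)$ by parallel transport, and denote the integral lattice by $H_\Z\subset H_\R$. Consider the map
\[
\Psi:\big\{(q,\lambda)\ \big|\ q\in\Delta,\ \lambda\in H^{1,1}(S_q)\cap H_\R\big\}\to H_\R,\qquad(q,\lambda)\mapsto\lambda,
\]
defined on a real vector bundle over $\Delta$. At $(q_1,\lambda_1)$, the differential of $\Psi$ maps the fiber directions onto $H^{1,1}(S_{q_1})\cap H_\R$. The quotient of $H_\R$ by this subspace is isomorphic to $H^{0,2}(S_{q_1})$ as a real vector space. By Griffiths' formula for the derivative of the Hodge filtration, the induced map from the base directions $\mathbb{V}$ to this quotient is $\mu_{q_1,\lambda_1}$ up to sign. Therefore $\Psi$ is a submersion at $(q_1,\lambda_1)$, and its image contains an open set. The image is stable under multiplication by real numbers. So it contains balls of arbitrarily large radius, and it meets every coset of $2H_\Z$ in $H_\Z$.

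Transport the class $[C]$ of Proposition \ref{prop:surjective} along a path in $\sU$ from $q_0$ to $q_1$. Since $\Phi$ is a flat class, we obtain $\eta\in H_\Z$ with $\eta\cdot\Phi=1$. Choose $(q,\lambda)$ with $\Psi(q,\lambda)\in\eta+2H_\Z$. Then $\lambda$ is an integral $(1,1)$-class on $S_q$ of odd fiber degree. By Lemma \ref{lem:odd}, we have $q\in\Delta\cap\sN$.
\end{proof}

\section{\textbf{\textup{Potential density}}}

We are now ready to state and prove the main results. The first concerns the complete family of double covers of $V_5$. Recall from Propositions \ref{prop:CY} and \ref{prop:moduli} that its members are smooth, simply connected Calabi-Yau threefolds with $(h^{1,1},h^{2,1})=(1,101)$.

\begin{thm}\label{thm:main}
Let $\mathcal{P}$ be the set of $q\in H^0(V_5,\sO(4))$ with the following property: $Y_q$ is smooth, and there is a number field $k$ such that $q$ is defined over $k$ and $Y_q(k)$ is Zariski dense in $Y_q$. Then $\mathcal{P}$ is dense in $H^0(V_5,\sO(4))\simeq\C^{105}$ for the Euclidean topology.

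In particular, in the local deformation space of every smooth member of the family, the threefolds which are defined over a number field and satisfy potential density form a dense subset.
\end{thm}

\begin{proof}
For $d\geq0$, let $I_d$ be the set of triples $(q,v(u),h(u))$ with $q\in\sU$ which satisfy (\ref{eq:section}), where the coefficients of $v(u)$ are coprime of degree $d$. This is a quasi-affine variety defined over $\Q$, and $\sN$ is the union of the images of $I_d(\C)$ in $\sU$. For a variety over $\Qb$, the $\Qb$-points are dense in the complex points for the Euclidean topology. Hence, by Proposition \ref{prop:NL}, the union of the images of $I_d(\Qb)$ is dense in $\mathbb{V}$.

A point of $I_d(\Qb)$ gives a number field $k$, a point $q\in\sU(k)$ and a section of $p$ over $k$. By Proposition \ref{prop:section}, we have $q\in\mathcal{P}$. This proves the first claim. By Proposition \ref{prop:moduli} (1), the classifying map from a neighborhood of $q$ to the local deformation space of $Y_q$ is a submersion whenever $Y_q$ is smooth. The second claim follows.
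\end{proof}

For $V_{22}$, the Noether-Lefschetz loci are not needed, and the result holds on a Zariski open set of branch divisors.

\begin{thm}\label{thm:MU}
Let $Q=\{q=0\}$ be a smooth quadric section of the Mukai-Umemura threefold $V_{22}$, defined over a number field. If $Q$ does not contain the closed orbit $\Gamma$, then the double cover $Y_q$ satisfies potential density. These double covers form a $56$ dimensional family of simply connected Calabi-Yau threefolds with $(h^{1,1},h^{2,1})=(1,65)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:rational}, the surface $S_q$ is rational over some number field $k$ over which $q$ is defined. Hence $S_q(k)$ is Zariski dense. By Lemma \ref{lem:reduced} and Proposition \ref{prop:reduction}, $Y_q(k)$ is Zariski dense. A general quadric section is smooth and does not contain $\Gamma$, so the last claim follows from Propositions \ref{prop:CY} and \ref{prop:moduli} (2).
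\end{proof}

\begin{rem}
The number field in Theorem \ref{thm:main} depends on $q$, and the proof gives no bound for its degree. For the rational points $q$ of $\mathcal{A}\cap\sU$ in Lemma \ref{lem:special}, the section is defined over $\Q$, and we can take $k=\Q$.
\end{rem}

\begin{rem}\label{rem:limits}
The general conjecture predicts potential density for every smooth $Y_q$ over a number field, and Theorem \ref{thm:main} does not reach this. For $q\in\sU(\Qb)$, Proposition \ref{prop:reduction} reduces it to potential density for the surface $S_q$. What remains open there is the case $q\notin\sN$, in which $S_q$ is a genus one fibration over $\PP^1$ without a section.
\end{rem}

\appendix

\section{\textbf{\textup{The Pell equation for a degenerating quartic}}}

We prove the lemma used in Proposition \ref{prop:step}. It is a concrete form of the familiar fact that the kernel of reduction is torsion-free in residue characteristic zero.

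\begin{lem}\label{lem:Pell}
Let $L$ be a field with a discrete valuation whose residue field has characteristic zero. Let $D\in L[s]$ be a polynomial of degree four with integral coefficients, whose reduction $\overline D$ has degree three. Then $M^2-DN^2=1$ has no solution $M,N\in L[s]$ with $N\neq0$.
\end{lem}

\begin{proof}
Let $\varpi$ be a uniformizer, and let $\mathrm{ord}$ be the Gauss valuation on $L[s]$, i.e., the minimum of the valuations of the coefficients. Suppose that there is a solution.

We first show that $M$ is integral with $\overline M=\pm1$. Put $m=\min(\mathrm{ord}\,M,\mathrm{ord}\,N)$. If $m<0$, we multiply the equation by $\varpi^{-2m}$ and reduce. We obtain $M_0^2=\overline DN_0^2$ with $(M_0,N_0)\neq(0,0)$, which is impossible since $\deg\overline D$ is odd. Thus $M$ and $N$ are integral, and $\overline M^2-\overline D\,\overline N^2=1$. Comparing the parities of the degrees again, we find $\overline N=0$ and $\overline M=\pm1$.

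Next we differentiate the equation in $s$:
\[
2MM'=N(D'N+2DN').
\]
Since $M$ and $N$ are coprime, we have $M'=\ell N$ for some $\ell\in L[s]$. We have $\deg M=\deg N+2$, so that $\deg\ell=1$. Dividing by $N$, we obtain
\[
2M\ell=D'N+2DN'.
\]
Put $j=\mathrm{ord}\,N$, and let $N_1\neq0$ be the reduction of $\varpi^{-j}N$. As $\mathrm{ord}\,M=0$, the polynomial $\varpi^{-j}\ell$ is integral. Its reduction $\ell_1$ satisfies
\[
\pm2\,\ell_1=\overline D'N_1+2\,\overline DN_1'.
\]
On the right hand side, the coefficient of $s^{\deg N_1+2}$ is $3+2\deg N_1$ times the product of the leading coefficients of $\overline D$ and $N_1$. This is nonzero in characteristic zero. The left hand side has degree at most one, which is a contradiction.
\end{proof}

\end{document}
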